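\documentclass{article}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}

\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathrm{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\h}{\mathsf{h}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\lp}{\mathrm{lp}}
\newcommand{\alp}{\alpha_{\mathrm{LP}}}
\newcommand{\Supp}{\mathrm{Supp}}
\newcommand{\cyc}{\mathrm{cyc}}
\newcommand{\com}{\mathrm{com}}

\begin{document}

\title{The Quantum Space Complexity of Approximating Constraint Satisfaction Problems in One Pass}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine how many qubits a one-pass streaming algorithm needs to approximate a constraint satisfaction problem better than the basic linear program does. For every such problem on $n$ variables the answer is $\Theta(n\log n)$. In particular, beating the ratio $1/2$ for Max-Cut takes $\Omega(n\log n)$ qubits. The previous bound was $\Omega(n)$ qubits, for Max-Cut and for problems to which it reduces.

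The lower bound follows from a lemma on local hash functions. Their output looks uniform to a quantum observer even if both the output and the memory of the observer are larger than the hashed string. The proof resembles Traxler's Fourier analysis of local hashing, but works with matrix-valued functions.
\end{abstract}

\section{Introduction}

We prove a tight space lower bound for quantum algorithms which read the constraints of a constraint satisfaction problem (CSP) once and then estimate its value. We view the problem in terms of local hashing, as studied by Traxler \cite{Traxler12}. He shows that hash functions with few input bits per output bit extract randomness from distributions of high min-entropy, and uses them to reduce approximate counting to satisfiability. We apply local hashing to a different question. A stream of planted constraints is a local hash of the planted assignment, and we show that a small quantum memory cannot tell this hash from noise.

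\subsection{Quantum Streaming Complexity}

With $O(n\log n)$ bits an algorithm can store a sample of $O(n)$ constraints. This gives any approximation ratio below $1$ \cite{ChouGSVV22,Singer25}. The question is when less space is enough.

For Max-Cut the ratio $1/2$ is trivial. Kapralov and Krachun \cite{KapralovK19} show that any better ratio needs $\Omega(n)$ bits. Fei, Minzer, and Wang \cite{FeiMW26b} and Singer, Tulsiani, and Velusamy \cite{SingerTV26} extend this to every CSP, with $1/2$ replaced by the integrality ratio $\alp$ of the basic linear program. Less is known for quantum memory. Kallaugher and Parekh \cite{KallaugherP22} prove a bound of $\Omega(n)$ qubits for Max-Cut, and Wang and Yang \cite{WangY26} transfer it to Max-$k$SAT by a reduction. These results leave open whether $\alp$ is a barrier for quantum algorithms in general, and whether $O(n)$ qubits could suffice even for Max-Cut. Our result answers both questions.

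\emph{For every CSP and every ratio $a$ with $\alp<a<1$, a one-pass quantum streaming algorithm with approximation ratio $a$ needs $\Omega(n\log n)$ qubits, and this many are sufficient.}

The bound covers classical algorithms as a special case. For these and for Max-Cut it is Conjecture 2 in Singer's list \cite{Singer25}. Our subject is quantum memory. As in \cite{KapralovK19,KallaugherP22}, the order of the stream is adversarial. We do not treat random order or several passes.

\subsection{Algorithms Below the Threshold}

Classical lower bounds for streaming CSPs do not transfer to quantum algorithms automatically. Kallaugher, Parekh, and Voronova \cite{KallaugherPV24} reach the ratio $0.4844$ for Max-DiCut with polylogarithmically many qubits, where a classical algorithm needs $\Omega(\sqrt n)$ bits. Wang and Yang \cite{WangY26} find a similar advantage for Max-$k$SAT. Our theorem says that no such advantage exists above $\alp$, not even a logarithmic one.

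The threshold cannot be lowered. Azarmehr, Behnezhad, and Ferrante \cite{AzarmehrBF26} reach every ratio below $\alp$ in one pass with $o(n)$ classical bits.

\subsection{Comparison to Traxler's Hashing Lemma}

The argument in \cite{Traxler12} has two parts. An inequality bounds the squared Fourier coefficients of a distribution, summed with weights which decay geometrically in the level, in terms of its min-entropy. This makes the next sparse parity almost unbiased. An induction over the output bits then keeps the min-entropy from falling too fast. Our proof has a similar outline, with the distribution replaced by the function which maps the hidden string $x$ to the state of the memory. Three things change.

First, the memory is larger than $x$, so its size says nothing about the entropy left in $x$. We use instead that the observer cannot remember which variables were hashed together. Two matchings drawn from the posterior of the same memory form few cycles, because each cycle costs about $\log n$ qubits. This gives our entropy bound and is the source of the logarithmic factor.

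Second, entropy controls the weighted spectrum well enough only if the weights decay at a constant rate. A linear number of hash values requires rates down to about $n^{-1/2}$. We reach them by a recursion over batches of hash values.

Third, we cannot condition on the content of a quantum memory. We replace conditioning by an inequality for pairs of channels.

\subsection{Further related work}

Hash functions given by matchings appear in Gavinsky et al.\ \cite{GavinskyKKRW08}, and their use for Max-Cut is due to Kapralov, Khanna, and Sudan \cite{KapralovKS15}. Tracking the Fourier levels from batch to batch is the idea of \cite{KapralovK19}; see also \cite{ChouGSVV22}. Its version in \cite{KallaugherP22} uses trace norms and the matrix hypercontractive inequality \cite{BenAroyaRW08}. Both proofs let the algorithm see all earlier matchings for free, and in that model $O(n)$ bits suffice. Our reduction from integrality gaps is the one of \cite{FeiMW26a,FeiMW26b}. For exact graph problems such as connectivity, classical bounds of order $n\log n$ are due to Sun and Woodruff \cite{SunW15}.

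The matrix norm we use is the one behind the quantum collision entropy in Renner's privacy amplification \cite{Renner05}. The associated measurement is the pretty good measurement \cite{HausladenW94}.

\section{Preliminaries}

Logarithms are to base $2$, except for $\ln$. The identity matrix is $I$, and $\|\cdot\|_1$ and $\|\cdot\|_2$ are the trace norm and the Frobenius norm. An \emph{effect} is a matrix $A$ with $0\preceq A\preceq I$. A \emph{channel} is a completely positive trace-preserving map. A channel does not increase the trace norm of any matrix. For $\tau\succ0$ we put
\[
\langle X,Y\rangle_\tau:=\tr(X^*\tau^{-1/2}\,Y\tau^{-1/2}),\qquad \|X\|_\tau:=\|\tau^{-1/4}X\tau^{-1/4}\|_2 .
\]
If $X,Y\succeq0$ then $\langle X,Y\rangle_\tau\geq0$. H\"older's inequality gives the first of the following bounds, and $\|X\|_2\leq\|X\|_1$ gives the second:
\begin{equation}\label{eq:norms}
\|X\|_1^2\leq\tr(\tau)\,\|X\|_\tau^2,\qquad\qquad \|X\|_\tau^2\leq2^s\,\|X\|_1^2\quad\text{if }\tau\succeq2^{-s}I .
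\end{equation}

For $T\in\Z_q^V$ let $|T|$ be the size of its support $\Supp(T)$, and let $\chi_T(x):=\exp(2\pi\sqrt{-1}\;T\cdot x/q)$. A scalar or matrix-valued function $f$ on $\Z_q^V$ has the Fourier coefficients $\widehat f(T):=\E_x f(x)\overline{\chi_T(x)}$. A distribution on $\Z_q^k$ is \emph{one-wise uniform} if each of its $k$ marginals is uniform.

A CSP is given by a finite alphabet $\Sigma$ and a family of predicates $\Sigma^k\to\{0,1\}$ with $k\geq2$, none of them identically $0$. An instance $F$ is a list of constraints, each applying a predicate to $k$ distinct variables. Its value $\val(F)$ is the largest fraction of constraints satisfied by one assignment. The \emph{basic linear program} chooses a distribution on $\Sigma$ for each variable and a distribution on $\Sigma^k$ for each constraint, with consistent marginals. It maximizes the average probability that a constraint is satisfied. We write $\lp(F)$ for its optimum and put $\alp:=\inf_F\val(F)/\lp(F)$.

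A \emph{one-pass algorithm with $s$ qubits} starts in a fixed state of dimension $2^s$. For each element of the stream it applies a channel, which may depend on the element and on its position. At the end it measures. Classical memory counts towards $s$, while running time and random bits are free. The algorithm has \emph{ratio} $a$ if its output lies in $[a\,\val(F),\val(F)]$ with probability at least $2/3$.

\begin{definition}
Let $\h$ be a random function on $\Z_q^V$ which is presented as a stream of pairs $(e,b)$. The \emph{row} $e$ is a tuple of $k$ variables and the \emph{label} $b\in\Z_q^k$ is computed from $x_e$. In the \emph{planted} stream $x$ is uniform. In the \emph{null} stream all labels are replaced by independent uniform ones. We call $\h$ an \emph{$(s,\eps)$-hash function for quantum streams} if, for every one-pass algorithm with $s$ qubits, the average final states on the two streams differ by at most $\eps$ in trace norm.
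\end{definition}

\section{Local Hashing Against Quantum Memory: Construction and Analysis}

We first define the hash function. We then express the distance between the two streams through the Fourier spectrum of the memory, and finally bound this spectrum.\\

\noindent\textbf{Construction of $\h$:} Fix constants $k,q\geq2$, $N$, and $R$, and let $n$ be even. The set $V$ of variables consists of $N$ blocks of size $n$. There are $R$ independent \emph{rounds}. For each round fix an ordered list of $k$ distinct blocks and a one-wise uniform distribution $\mu$ on $\Z_q^k$. The round has $n/2$ rows. The $i$-th variable of a row is drawn uniformly from those variables of the $i$-th block which the round has not used yet. The label of the row $e$ is $x_e+w$ for a fresh $w\sim\mu$.\\

\noindent Thus each round is a random matching with $k$ variables per edge.

\subsection{Hashing, Quantum Memory, and the Fourier Spectrum}

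Fix an algorithm with $s$ qubits and a constant $p$ such that $1/p$ is an integer. We cut each round into $1/p$ consecutive \emph{batches} of at most $pn$ rows. In total there are $J:=R/p$ batches. Let $S_j$ be the set of variables in batch $j$, and let $H_j:=(S_1,\dots,S_j)$. Given $H_j$, let $f_j(x)$ be the state after $j$ batches of the planted stream for $x$, and let $\sigma_j$ be the state after $j$ batches of the null stream.

Fix $H_{j+1}$, write $S=S_{j+1}$, and let $y$ be batch $j+1$ of the null stream. Its rows form a uniform ordered perfect matching of the $k$ parts of $S$, independent of the earlier batches. We attach each label coordinate to its variable, so that the labels form a uniform vector $b\in\Z_q^S$. Let $\Lambda_y$ be the channel applied during the batch. Then
\begin{equation}\label{eq:update}
f_{j+1}(x)=\E_y\,L_y(x)\,\Lambda_y(f_j(x)),\qquad L_y(x):=\prod_e q^k\mu(b_e-x_e).
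\end{equation}
Put $\widetilde\mu(\gamma):=\E_{w\sim\mu}\overline{\chi_\gamma(w)}$. This has modulus at most $1$ and vanishes if $|\gamma|=1$. Hence the factor of $e$ in $L_y$ is $1+\psi_e$, where
\[
\psi_e(x):=\sum_{|\gamma|\geq2}\widetilde\mu(\gamma)\,\chi_\gamma(b_e)\,\overline{\chi_\gamma(x_e)} .
\]
We call $\Gamma\in\Z_q^V$ \emph{admissible} for $y$ if $\Supp(\Gamma)\subseteq S$ and no row contains exactly one variable of $\Supp(\Gamma)$. Writing $\widetilde\mu(\Gamma):=\prod_e\widetilde\mu(\Gamma_e)$, we have $L_y=\sum_\Gamma\widetilde\mu(\Gamma)\chi_\Gamma(b)\,\overline{\chi_\Gamma}$, summed over admissible $\Gamma$.

We measure Fourier coefficients relative to the matrices
\[
\tau_0:=\widehat{f_0}(0)+2^{-s}I,\qquad \tau_{j+1}:=\E_y\Lambda_y(\tau_j)+\widehat{f_{j+1}}(0)+2^{-s}I .
\]
The matrix $\tau_j$ depends only on $H_j$ and has trace $2j+2$. With $C:=2^{14}k^7q^{2k}$ we define
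\begin{gather*}
W_j(t):=\E_{H_j}\sum_{|T|=t}\|\widehat{f_j}(T)\|_{\tau_j}^2,\qquad \Phi_j(\rho):=\sum_{t\geq0}W_j(t)\,\rho^t,\\
\Delta_j:=\sum_{t\geq1}W_j(t)\,(Cpt/n)^{t/2}.
\end{gather*}
The function $\Phi_j$ resembles Traxler's weighted spectrum. The next lemma says that $\Delta_j$ bounds the bias of batch $j+1$.

\begin{lemma}\label{lemma:bias}
1. Let $|T|=t$. Let $Y$ count the variables of $\Supp(T)$ which share a row of batch $j+1$ with another variable of $\Supp(T)$. For every $H_j$ and $\rho\geq0$, with $0^0=1$,
\[
\E(\rho^{t-Y}\mid H_j)\leq\big(\rho+7\sqrt{pt/n}\big)^t .
\]

\noindent2. $\E_{H_J}\|\widehat{f_J}(0)-\sigma_J\|_1\leq\sum_{j<J}\sqrt{(2J+2)\,\Delta_j}$.
\end{lemma}

\subsection{Analysis of the Hash Function}

In this section $0<\eta\leq1$ is a constant. The phrase ``$n$ is large'' allows a dependence on $k,q,N,R,p,\eta$, but not on the algorithm.

\subsubsection{Two Inequalities}

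For a classical memory we could draw two inputs $y,y'$ from the posterior and bound a function of the pair by its maximum. The first inequality permits this step for a quantum memory. For $m=1$ it is the known monotonicity of $\|\cdot\|_\tau$ under channels \cite{Petz96}.

\begin{lemma}\label{lemma:multiplier}
Let $y,y'$ be independent copies of a random variable with finite range. Let $\Lambda_y$ be channels, and let $\tau,\tau'\succ0$ satisfy $\E_y\Lambda_y(\tau)\preceq\tau'$. Assume $m(y',y)=\overline{m(y,y')}$ and $|m(y,y')|\leq1$. Then, for all matrices $\Psi_y$,
\[
\big|\E_{y,y'}\,m(y,y')\,\langle\Lambda_y(\Psi_y),\Lambda_{y'}(\Psi_{y'})\rangle_{\tau'}\big|\leq\E_y\|\Psi_y\|_\tau^2 .
\]
\end{lemma}

The second inequality takes the place of a min-entropy bound. Consider a test of the memory which may depend on $x$. If it passes with sufficiently small exponential probability on the null stream, then it passes with exponentially small probability on the planted stream.

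\begin{lemma}\label{lemma:entropy}
Let $s\leq\frac12\eta n\log n$ and let $n$ be large. Stop the stream after any fixed number of rows. Let $f(x)$ and $\sigma$ be the planted and the null state, averaged over the rows. Then, for all effects $A(x)$,
\[
\E_x\tr(A(x)f(x))\leq2q^{\eta n}\,\big(\E_x\tr(A(x)\sigma)\big)^{2^{-kR}} .
\]
\end{lemma}

It gives a bound on the spectrum. It is essential that the constant $B$ depends neither on $p$ nor on $\eta$.

\begin{lemma}\label{lemma:spectrum}
Let $B:=q^2N2^{kR}$, let $s\leq\frac14\eta n\log n$, and let $n$ be large. Then $\Phi_j(\rho)\leq3e^{Bn\rho^2}$ for all $j\leq J$ and $\sqrt\eta\leq\rho\leq1$.
\end{lemma}

\subsubsection{Many Batches}

A row of a new batch changes a frequency $T$ in one of three ways. If it avoids $T$, it can add two or more variables to $T$. There are linearly many such rows, but the memory limits their effect. If it meets $T$ once, it cannot shorten $T$. If it meets $T$ more often, it can shorten $T$, but this is rare by Lemma \ref{lemma:bias}. The three cases produce the exponential factor, the term $\Phi_j(C\rho)$, and the term $\Delta_j$ below.

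\begin{lemma}\label{lemma:step}
Let $s\leq\frac14\eta n\log n$ and let $n$ be large. For $j<J$ and $0\leq\rho\leq1/C$,
\[
\Phi_{j+1}(\rho)\leq2\,e^{C(\eta+\rho)n\rho^2}\,\big(\Phi_j(C\rho)+\Delta_j\big).
\]
\end{lemma}

We iterate this bound over the batches. Lemma \ref{lemma:spectrum} controls the high levels in $\Delta_j$, and the induction hypothesis controls the low ones.

\begin{lemma}[Main Lemma]\label{lemma:main}
For all $k,q,N,R$ and $\eps>0$ there is $c>0$ such that, for all large even $n$, the function $\h$ is a $(c\,n\log n,\eps)$-hash function for quantum streams.
\end{lemma}

\subsubsection{Limits of the Main Lemma}

The order $n\log n$ is optimal, since $O(n\log n)$ bits hold the entire stream. It is also necessary that old rows are not available for free. Otherwise the algorithm could store all labels in $O(n)$ bits. Our constant $c$ is very small, and we have not tried to improve it.

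\section{Space Complexity of Approximating CSPs}

The reduction is shown in Fig.\ \ref{figure:reduction}. It replaces each variable of a fixed instance $F$ by a block and each constraint by a round. On the null stream it produces a random instance whose value is at most about $\val(F)$. On the planted stream the string $x$ encodes an assignment of value about $\lp(F)$.

\begin{figure}[ht]
\small
Given: an instance $F$ with $N$ variables and $R$ constraints, and a rational optimal solution of its basic linear program.\vspace{5pt}\\
1. Let $q\geq2$ be a common denominator of the solution.\\
2. For each variable $v$ choose $\phi_v:\Z_q\to\Sigma$ which maps the uniform\\
\hspace*{12pt}distribution to the distribution of $v$.\\
3. For each constraint, on variables $v_1,\dots,v_k$, make a round on the blocks\\
\hspace*{12pt}$v_1,\dots,v_k$. To sample from its $\mu$, draw $(a_1,\dots,a_k)$ from the distribution\\
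\hspace*{12pt}of the constraint, and then each $w_i$ uniformly from $\phi_{v_i}^{-1}(a_i)$.\\
4. For each pair $(e,b)$ of the stream:\\
5. \hspace*{20pt}If $b=0$, output the predicate of the current round applied to $e$.
\caption{From the stream of $\h$ to a stream of constraints}
\label{figure:reduction}
\end{figure}

\begin{theorem}\label{theorem:main}
1. \textbf{(Integrality Gaps)} Let $F$ be an instance of a CSP and let $\eps>0$. Consider a one-pass quantum algorithm which, for instances with $n$ variables and $O(n)$ constraints, distinguishes value at least $\lp(F)-\eps$ from value at most $\val(F)+\eps$ with probability at least $\frac12+\eps$. It uses $\Omega(n\log n)$ qubits.\\

2. \textbf{(Space Complexity of Approximation)} Let $\alp<a<1$. On streams of polynomial length, $\Theta(n\log n)$ qubits are necessary and sufficient for the ratio $a$.\\

3. \textbf{(Max-Cut)} Let $\eps>0$. Distinguishing bipartite simple graphs on $n$ vertices from simple graphs in which every cut has at most a fraction $\frac12+\eps$ of the edges, in one pass and with probability $2/3$, needs $\Omega(n\log n)$ qubits.
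\end{theorem}

\newpage
\appendix

\begin{center}
\huge{\textbf{Appendix}}
\end{center}

\section{Proof of Lemma \ref{lemma:bias}}

\begin{proof}
\textbf{Claim 1.} Fix a set $X\subseteq\Supp(T)$ of $l\geq1$ variables. If $X$ is the set counted by $Y$, then it is covered by $a$ rows for some $1\leq a\leq\min(l/2,pn)$. There are at most $(epn/a)^a\,a^l$ ways to choose the positions of these rows and to distribute $X$ among them. Each way is either impossible or prescribes the outcomes of $l$ draws. A draw has a prescribed outcome with conditional probability at most $2/n$, since at least half of its block is unused. So the probability of the event is at most
\[
\sum_a(epn/a)^a(2a/n)^l\leq\sum_a(2\sqrt e)^l\,(pa/n)^{l/2}\leq\big(7\sqrt{pt/n}\big)^l .
\]
The first step uses $a/n\leq p$ and $a\leq l/2$. The second uses that there are at most $2^l$ values of $a$. Multiply by $\rho^{t-l}$ and sum over all $X$, including the empty set.

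\textbf{Claim 2.} By Eq.\ \ref{eq:update},
\[
\widehat{f_{j+1}}(0)-\E_y\Lambda_y(\widehat{f_j}(0))=\E_y\Lambda_y(D_y),\qquad D_y:=\sum_{T\neq0}\widetilde\mu(T)\chi_T(b)\,\widehat{f_j}(T),
\]
where the sum is over admissible $T$. The characters $\chi_T(b)$ are orthonormal. An admissible $T$ has $Y=|T|$, and $\widehat{f_j}(T)$ and $\tau_j$ depend only on $H_j$. Claim 1 with $\rho=0$ thus gives
\[
\E_{H_{j+1}}\E_y\|D_y\|_{\tau_j}^2\leq\sum_{t\geq1}W_j(t)(49pt/n)^{t/2}\leq\Delta_j .
\]
We have $\sigma_{j+1}=\E_y\Lambda_y(\sigma_j)$, and channels contract the trace norm. By Eq.\ \ref{eq:norms} and Jensen's inequality, $\E\|\widehat{f_j}(0)-\sigma_j\|_1$ grows by at most $\sqrt{(2J+2)\Delta_j}$ from $j$ to $j+1$. It is $0$ for $j=0$.
\end{proof}

\section{Proof of Lemma \ref{lemma:multiplier}}

\begin{proof}
Write $\Lambda_y(X)=\sum_aK_{y,a}XK_{y,a}^*$ with $\sum_aK_{y,a}^*K_{y,a}=I$. Consider the Hilbert space of families $X=(X_y)$ of matrices with the inner product $\E_y\tr(X_y^*X'_y)$. Define an operator on it by
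\begin{align*}
(\mathcal NX)_y&:=\E_{y'}\,m(y,y')\sum_{a,a'}N_{ya,y'a'}\,X_{y'}\,N_{ya,y'a'}^*,\\
N_{ya,y'a'}&:=\tau^{1/4}K_{y,a}^*\,\tau'^{-1/2}K_{y',a'}\,\tau^{1/4}.
\end{align*}
For $X_y:=\tau^{-1/4}\Psi_y\tau^{-1/4}$ the claim reads $|\langle X,\mathcal NX\rangle|\leq\langle X,X\rangle$. The operator $\mathcal N$ is self-adjoint, because $N_{ya,y'a'}^*=N_{y'a',ya}$ and $m$ is Hermitian. It therefore suffices to show that all its eigenvalues have modulus at most $1$. We do this by finding another norm in which $\mathcal N$ is a contraction.

Write an arbitrary family as $X_y=\tau^{1/4}O_y\tau^{1/4}$, and take the largest operator norm of an $O_y$ as its norm. Fix $y$ and put $G:=K_{y,a}^*\tau'^{-1/2}K_{y',a'}\tau^{1/2}$. Then
\[
\tau^{-1/4}(\mathcal NX)_y\,\tau^{-1/4}=\E_{y'}\,m(y,y')\sum_{a,a'}G\,O_{y'}G^*
\]
and
\[
\E_{y'}\sum_{a,a'}GG^*=\sum_aK_{y,a}^*\,\tau'^{-1/2}\big(\E_{y'}\Lambda_{y'}(\tau)\big)\tau'^{-1/2}K_{y,a}\preceq I .
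\]
Assume that all $O_{y'}$ have norm at most $1$. For unit vectors $v,w$, the entry of the first matrix between $v$ and $w$ has modulus at most $\E_{y'}\sum_{a,a'}\|G^*v\|\,\|G^*w\|$. This is at most $1$ by the Cauchy-Schwarz inequality.
\end{proof}

\section{Proof of Lemma \ref{lemma:entropy}}

\begin{proof}
For $1\leq r\leq R$ and $1\leq i\leq k$ define the hybrid stream $(r,i)$ as follows. Rounds before $r$ are null and rounds after $r$ are planted. In round $r$, the first $i$ coordinates of each label are planted and the others are uniform. Let $P_{r,i}$ be the probability that the test $A(x)$ passes on this stream.

The stream $(1,k)$ is the planted one. Since $\mu$ is one-wise uniform, $(r,1)$ equals $(r+1,k)$, and $(R,1)$ is the null stream. We show for $i\geq2$ that
\begin{equation}\label{eq:hybrid}
P_{r,i}\leq\big(2q^{\eta n}\,P_{r,i-1}\big)^{1/2}.
\end{equation}
The lemma follows by chaining fewer than $kR$ of these bounds.

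In both streams the state before round $r$ does not depend on $x$. Given $x$, the later rounds act as one fixed channel, which we absorb into the effect $A(x)$. Let $M\leq n/2$ be the number of rows of round $r$ which are read. We condition on the first $i-1$ coordinates of these rows and of their labels, and on the set $S$ of variables in their $i$-th coordinates. By Jensen's inequality it suffices to prove Eq.\ \ref{eq:hybrid} under this conditioning.

The conditional law of $x$ is the same in both streams. For $l\in[M]$ let $z_l$ consist of the first $i-1$ coordinates of $b_l-x_{e_l}$. The $z_l$ and the $x_u$ with $u\in S$ are independent. Each $z_l$ is distributed as $w_{<i}$ for $w\sim\mu$, and each $x_u$ is uniform.

Let $y=(\lambda,\beta)$ describe the $i$-th coordinates. Here $\lambda:[M]\to S$ is a bijection and $\beta\in\Z_q^M$. In stream $(r,i-1)$, $y$ is uniform and independent of $x$. In stream $(r,i)$ it has, given $x$, the density
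\[
\ell_y(x):=\prod_{l\in[M]}q\,\Pr_{w\sim\mu}\big(w_i=\beta_l-x_{\lambda(l)}\;\big|\;w_{<i}=z_l\big).
\]
The coordinates after the $i$-th are independent of $(x,y)$. Averaging over them, we obtain the same state $\omega_y$ after the round in both streams.

Put $\omega:=\E_y\omega_y$ and $g(x):=\E_y\ell_y(x)\omega_y$, and restrict all matrices to the support of $\omega$. Since $\tr(\omega^{1/2}A\omega^{1/2}A)\leq\tr(A\omega)$ for an effect $A$, the Cauchy-Schwarz inequality gives
\[
\E_x\tr(A(x)g(x))\leq\big(\E_x\|g(x)\|_\omega^2\big)^{1/2}\,\big(\E_x\tr(A(x)\omega)\big)^{1/2}.
\]
It remains to show that $\E_x\|g(x)\|_\omega^2\leq2q^{\eta n}$. We have
\[
\E_x\|g(x)\|_\omega^2=\E_{y,y'}\,\kappa(y,y')\;\E_x\big(\ell_y(x)\ell_{y'}(x)\big),\qquad\kappa(y,y'):=\langle\omega_y,\omega_{y'}\rangle_\omega\geq0 .
\]

The factors of $\ell_y\ell_{y'}$ are the edges of a graph on $[M]\cup S$. This graph is a disjoint union of $\cyc$ cycles, where $\cyc$ is the number of cycles of the permutation $\lambda^{-1}\lambda'$. Each factor is at most $q$. It has mean $1$ over $x_u$ for fixed $z_l$. It also has mean $1$ over $z_l$ for fixed $x_u$, because $w_i$ is uniform. Bound one factor of each cycle by $q$, and integrate the remaining paths starting from an end. This gives $\E_x(\ell_y\ell_{y'})\leq q^{\cyc}$.

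Since $\E\kappa=\|\omega\|_\omega^2=1$, the pairs with $\cyc\leq\eta n$ contribute at most $q^{\eta n}$. For the other pairs we use $\omega_y\preceq I$. It gives $\kappa(y,y')\leq\tr(\omega^{-1}\omega_{y'})$, and the mean of this bound over $y'$ is at most $2^s$. For fixed $y'$ the permutation $\lambda^{-1}\lambda'$ is uniform, so
\[
\E_y\,n^{\cyc}=\frac{n(n+1)\cdots(n+M-1)}{M!}\leq4^n .
\]
Hence $\Pr_y(\cyc>\eta n)\leq4^nn^{-\eta n}$. These pairs contribute at most $2^s(4q)^nn^{-\eta n}$, which is at most $1$ for large $n$ because $2^s\leq n^{\eta n/2}$.
\end{proof}

\section{Proof of Lemma \ref{lemma:spectrum}}

\begin{proof}
Put $Z(x,x'):=\sum_{u\in V}(q\,\mathbf 1[x_u=x'_u]-1)$ and $G_{x'}:=\tau_j^{-1/2}f_j(x')\tau_j^{-1/2}$. Then $G_{x'}\succeq0$ and $\E_{x'}G_{x'}\preceq I$, since $\tau_j\succeq\widehat{f_j}(0)$. Thus $\tr(G_{x'}f_j(x))$ is the density of a measure $\nu$ on triples $(H_j,x,x')$ of total mass at most $1$. Summing the characters gives
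\[
\Phi_j(\rho)=\int\prod_{u\in V}\big(1+\rho\,(q\,\mathbf 1[x_u=x'_u]-1)\big)\,d\nu\leq\int e^{\rho Z}\,d\nu ,
\]
where we used that every factor is non-negative for $\rho\leq1$.

Let the algorithm also record $H_j$ in a classical register. This takes at most $JNn$ more qubits, so Lemma \ref{lemma:entropy} applies for large $n$. For $a\geq0$ consider the test which reads $H_j$ and then applies the effect $\E_{x'}\big(G_{x'}\mathbf 1[Z(x,x')\geq a]\big)$. On the planted stream it passes with probability $\nu(Z\geq a)$. On the null stream $x$ is independent of the state. There it passes with probability at most $\exp(-2a^2/(q^2Nn))$, by Hoeffding's inequality. Therefore
\[
\nu(Z\geq a)\leq2q^{\eta n}\exp(-2a^2/(Bn)).
\]
With $z^2:=Bn\rho^2/2$ we get
\[
\Phi_j(\rho)\leq1+2q^{\eta n}\int_0^\infty\rho\,e^{\rho a-2a^2/(Bn)}\,da\leq1+2q^{\eta n}\sqrt\pi\,z\,e^{z^2/4}\leq1+2q^{\eta n}e^{z^2}.
\]
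Finally, $q^{\eta n}\leq e^{z^2}$ because $\rho^2\geq\eta$ and $B/2\geq\ln q$.
\end{proof}

\section{Proof of Lemma \ref{lemma:step}}

\begin{proof}
Fix $H_{j+1}$ and write $f,f',\tau,\tau'$ for $f_j,f_{j+1},\tau_j,\tau_{j+1}$. A row \emph{meets} $T$ if it contains a variable of $\Supp(T)$.\\

\noindent\textbf{Separating the rows.} Color each row red or blue, independently and uniformly, and regard the colors as part of $y$. Define
\[
g_y:=\prod_{e\text{ blue}}(1+2\psi_e),\qquad \Psi_y:=\sum_T\widehat f(T)\,\chi_T\prod_{e\text{ meets }T}2\cdot\mathbf 1[e\text{ red}]\,(1+\psi_e).
\]
Fix $T$ and average the corresponding term of $g_y\Psi_y$ over the colors. Each row contributes the factor $1+\psi_e$, whether it meets $T$ or not. So the average of $g_y\Psi_y$ over the colors is $L_yf$, and Eq.\ \ref{eq:update} becomes $f'(x)=\E_y\,g_y(x)\Lambda_y(\Psi_y(x))$.

The function $g_y$ depends only on the variables in blue rows, and $\Psi_y$ does not depend on them. Hence
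\[
\widehat{f'}(U)=\sum_{P,Q}\E_y\,\widehat{g_y}(P)\,\Lambda_y(\widehat{\Psi_y}(Q)),
\]
summed over the $2^{|U|}$ ways to write $U=P+Q$ with disjoint supports. Apply the Cauchy-Schwarz inequality to this sum, and then drop the condition on the supports. We obtain
\begin{equation}\label{eq:split}
\sum_U\rho^{|U|}\|\widehat{f'}(U)\|_{\tau'}^2\leq\sum_Q(2\rho)^{|Q|}\;\E_{y,y'}\,m(y,y')\,\big\langle\Lambda_y(\widehat{\Psi_y}(Q)),\Lambda_{y'}(\widehat{\Psi_{y'}}(Q))\big\rangle_{\tau'},
\end{equation}
where $m(y,y'):=\sum_P(2\rho)^{|P|}\,\overline{\widehat{g_y}(P)}\,\widehat{g_{y'}}(P)$.\\

\noindent\textbf{The blue rows.} The coefficient $\widehat{g_y}(P)$ vanishes unless $P$ is admissible for $y$, and its modulus is at most $2^{|P|/2}$. Thus $|m(y,y')|\leq\sum_X(4q\rho)^{|X|}$. Here $X$ ranges over the subsets of $S$ which no row of $y$ or $y'$ meets in exactly one variable. In particular $|m|\leq2^{kn}$.

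Join two variables of $S$ if they share a row in $y$ or in $y'$. This graph has degree at most $2k$. Let $\com(y,y')$ count the pairs of variables which share a row in both. In the subgraph induced by a set $X$ as above, every component has at least two variables. A component with exactly two is one of these common pairs. There are at most $kn(2k)^{2l}$ connected sets of size $l$, since each is traversed by a walk with $2l-2$ steps. A set $X$ is determined by its components, so
\[
|m(y,y')|\leq\exp\Big((4q\rho)^2\com(y,y')+kn\sum_{l\geq3}(16k^2q\rho)^l\Big).
\]
Call $(y,y')$ \emph{good} if $\com(y,y')\leq k^2\eta n$. This is a symmetric condition. By the choice of $C$ and since $\rho\leq1/C$, good pairs have $|m|\leq m_0:=e^{C(\eta+\rho)n\rho^2}$. By Lemma \ref{lemma:multiplier}, they contribute at most $m_0\,\E_y\|\widehat{\Psi_y}(Q)\|_\tau^2$ to the expectation in Eq.\ \ref{eq:split}.

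For two fixed coordinates, the rows of $y$ give a uniform bijection between the corresponding parts of $S$. It agrees with a fixed bijection in at least $l$ places with probability at most $1/l!$. So for each $y'$, the pair is bad with probability at most $k^2(e/(\eta n))^{\eta n}$. Eq.\ \ref{eq:norms} gives
\[
\|\Lambda_y(X)\|_{\tau'}^2\leq2^s\|X\|_1^2\leq2^s(2J+2)\|X\|_\tau^2
\]
for every matrix $X$. Bound the inner product in Eq.\ \ref{eq:split} by the mean of the two squared norms. The bad pairs then contribute at most
\[
2^{kn}\,2^s(2J+2)\,k^2(e/(\eta n))^{\eta n}\;\E_y\|\widehat{\Psi_y}(Q)\|_\tau^2 .
\]
For large $n$ the factor in front of the expectation is at most $1$. Altogether,
\begin{equation}\label{eq:blue}
\sum_U\rho^{|U|}\|\widehat{f'}(U)\|_{\tau'}^2\leq2m_0\,\E_y\sum_Q(2\rho)^{|Q|}\|\widehat{\Psi_y}(Q)\|_\tau^2 .
\end{equation}

\noindent\textbf{The red rows.} Fix the rows and the colors. We have
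\[
\widehat{\Psi_y}(Q)=\sum_Tc_{T,Q}\,\chi_{T-Q}(b)\,\widehat f(T),
\]
where $|c_{T,Q}|\leq2^{|T|}$ and $c_{T,Q}$ does not depend on $b$. The coefficient $c_{T,Q}$ vanishes unless $\Gamma:=T-Q$ is admissible and supported on rows which meet $T$. For fixed $Q$ the characters $\chi_{T-Q}(b)$ in this sum are distinct, hence orthonormal.

Let $|T|=t$ and let $Y$ be as in Lemma \ref{lemma:bias}. There are at most $q^{kt}$ choices of $\Gamma$. For each of them $|Q|\geq t-Y$. Indeed, a variable of $\Supp(T)$ outside $S$ stays in $\Supp(Q)$. A row which meets $T$ exactly once also contains a variable of $\Supp(Q)$, since $|\Gamma_e|\neq1$. Therefore
\[
\E_b\sum_Q(2\rho)^{|Q|}\|\widehat{\Psi_y}(Q)\|_\tau^2\leq\sum_T\|\widehat f(T)\|_\tau^2\,(8q^k)^t\rho^{t-Y}.
\]
Insert this into Eq.\ \ref{eq:blue} and average over $H_{j+1}$ and the rows. Recall that $f$ and $\tau$ depend only on $H_j$. Lemma \ref{lemma:bias} yields
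\[
\Phi_{j+1}(\rho)\leq2m_0\sum_tW_j(t)\,(8q^k)^t\big(\rho+7\sqrt{pt/n}\big)^t .
\]
For $t\geq1$ the factor of $W_j(t)$ is at most $(16q^k\rho)^t+(112q^k\sqrt{pt/n})^t$, and this is at most $(C\rho)^t+(Cpt/n)^{t/2}$. For $t=0$ it is $1$. The claim follows.
\end{proof}

\section{Proof of Lemma \ref{lemma:main}}

\begin{proof}
Choose $p\leq1/(4e^2BC)$ such that $1/p$ is an integer. This fixes $J$. Let $0<\delta\leq1$ be a constant which we choose at the end, and put
\[
\theta:=\delta\,C^{-3J},\qquad\rho_j:=\theta\,C^{-j},\qquad\delta_j:=\theta\,C^{3j},\qquad\eta:=\rho_J^2,\qquad c:=\eta/4 .
\]
Fix an algorithm with $s\leq c\,n\log n$ qubits. We show by induction on $j\leq J$ that
\begin{equation}\label{eq:induction}
\Phi_j(\rho)\leq3\cdot4^j\,e^{\delta_jn\rho^2}\qquad\text{for }0\leq\rho\leq\rho_j .
\end{equation}
The function $f_0$ is a constant state and $f_0\preceq\tau_0$. So $\Phi_0(\rho)=\|f_0\|_{\tau_0}^2\leq1$.

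Assume Eq.\ \ref{eq:induction} for some $j<J$. We have $\delta_j\leq1\leq B$ and $\rho_j\geq\sqrt\eta$. Together with Lemma \ref{lemma:spectrum} this gives $\Phi_j(\rho)\leq3\cdot4^je^{Bn\rho^2}$ on all of $[0,1]$. For $1\leq t\leq Nn$ take $\rho^2=t/(Bn)\leq1$. Then $W_j(t)\leq3\cdot4^je^t(Bn/t)^{t/2}$, and by the choice of $p$,
\begin{equation}\label{eq:levels}
W_j(t)\,(Cpt/n)^{t/2}\leq3\cdot4^j\,2^{-t}.
\end{equation}
Hence $\Delta_j\leq3\cdot4^j$. For $\rho\leq\rho_{j+1}$ we have $\eta+\rho\leq2\theta$, and Lemma \ref{lemma:step} gives
\[
\Phi_{j+1}(\rho)\leq2e^{2C\theta n\rho^2}\cdot3\cdot4^j\big(e^{C^2\delta_jn\rho^2}+1\big)\leq3\cdot4^{j+1}e^{\delta_{j+1}n\rho^2}.
\]
This completes the induction.

For large $n$ we may take $\rho=(\delta n)^{-1/2}$ in Eq.\ \ref{eq:induction}. Since $\delta_j\leq\delta$, we get $W_j(t)\leq3e\,4^J(\delta n)^{t/2}$. We use this for $t\leq t_0$ and Eq.\ \ref{eq:levels} for $t>t_0$. For every $j<J$ and every integer $t_0$,
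\[
\Delta_j\leq3\cdot4^J\Big(e\sum_{t=1}^{t_0}(Cp\,\delta\,t)^{t/2}+2^{-t_0}\Big).
\]
The number $J$ does not depend on $\delta$. Choose first $t_0$ large and then $\delta$ small, so that the right-hand side is at most $\eps^2/(J^2(2J+2))$. Lemma \ref{lemma:bias} now gives $\E_{H_J}\|\widehat{f_J}(0)-\sigma_J\|_1\leq\eps$. The average final states on the two streams are $\E_{H_J}\widehat{f_J}(0)$ and $\E_{H_J}\sigma_J$, so the lemma follows by convexity.
\end{proof}

\section{Proof of Theorem \ref{theorem:main}}

\begin{proof}
\noindent\textbf{Claim 1.} We prove the bound for $Nn$ variables with $n$ even. Other sizes follow by adding unused variables. Repeating the list of constraints of $F$ changes neither $\val(F)$ nor $\lp(F)$, and we keep the same solution of the linear program on all copies. We may therefore assume that
\begin{equation}\label{eq:rounds}
R\geq64\,(k+1)\,q^{2k}\,\eps^{-2}\,(1+N\ln|\Sigma|).
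\end{equation}
Apply the reduction of Fig.\ \ref{figure:reduction}. Each $\mu$ is one-wise uniform by the consistency of the marginals. Put $m:=q^{-k}Rn/2$. In both streams the labels of one round are independent and uniform. So $(1\pm o(1))\,m$ constraints are output with probability $1-o(1)$.\\

\noindent\textbf{Planted stream.} Give the value $\phi_v(-x_u)$ to each variable $u$ of block $v$. A row $e$ is output iff $-x_e=w$. Conditioned on this event, $-x_e$ has the distribution $\mu$. The values assigned to $e$ then follow the distribution which the linear program gives to the constraint of the round. The rows of one round are disjoint, so these experiments are independent within a round. By the law of large numbers in each round, the assignment satisfies a fraction $\lp(F)-o(1)$ of the output with probability $1-o(1)$.\\

\noindent\textbf{Null stream.} Fix an assignment in $\Sigma^V$, and let $G$ be the number of output constraints it satisfies. Each row is uniform in the product of its blocks and is output independently with probability $q^{-k}$. Choosing one uniform variable from each block defines a random assignment for $F$, so $\E G\leq\val(F)\,m$.

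Expose the $(k+1)Rn/2$ drawn variables and labels one at a time. Each step changes the conditional expectation of $G$ by at most $2$, because swapping two variables of a block affects at most two rows of the round. Azuma's inequality and Eq.\ \ref{eq:rounds} give
\[
\Pr\big(G\geq(\val(F)+\eps/2)\,m\big)\leq\exp\Big(-\frac{\eps^2Rn}{64(k+1)q^{2k}}\Big)\leq e^{-n}\,|\Sigma|^{-Nn}.
\]
By a union bound over the assignments, the output has value at most $\val(F)+\eps$ with probability $1-o(1)$.\\

\noindent The reduction runs in one pass. It needs only a counter of $O(\log n)$ bits for the position in the output. An algorithm as in the claim therefore separates the planted and the null stream with advantage $2\eps-o(1)$, and by averaging we may fix its random bits. By the Main Lemma it needs $\Omega(n\log n)$ qubits.\\

\noindent\textbf{Claim 2.} The upper bound is the classical sampling algorithm \cite{ChouGSVV22,Singer25}. For the lower bound choose $F$ with $\val(F)<a\,\lp(F)$. Then choose $0<\eps\leq1/6$ with $\val(F)+\eps<a\,(\lp(F)-\eps)$. An algorithm with ratio $a$ solves the problem of Claim 1.\\

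\noindent\textbf{Claim 3.} Let $F$ be the complete graph on $N$ vertices. Take $q=2$, and let each $\mu$ be uniform on $\{(0,1),(1,0)\}$. Then $\lp(F)=1$ and $\val(F)\leq N/(2N-2)$. For a large constant $N$ we have $\val(F)\leq\frac12+\frac\eps2$, and $R=\binom N2$ satisfies Eq.\ \ref{eq:rounds} for $\eps/2$ without repeating any constraint. Each pair of blocks is used by just one round, so the output graph is simple. On the planted stream every output edge is cut by $x$, so the graph is bipartite. The rest of the argument is as for Claim 1.
\end{proof}

\end{document}
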